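\documentclass[conference]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\EQ}{\operatorname{EQ}}

\begin{document}

\title{Finding Small $k$-Cliques Without QRAM and Large $k$-Cliques Faster Than Grover Search}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Grover's algorithm finds a $k$-clique in an $n$-vertex graph in about $\binom nk^{1/2}$ iterations. In the gate-based implementation of Metwalli, Le Gall and Van Meter, and in its successors, every iteration reads the whole graph. We improve both factors of this cost. Without quantum RAM (QRAM), we find a triangle with $O(n^2)$ gates in total, which is optimal, a 4-clique with $O(n^2\log^{3/2}n)$ gates, and a $k$-clique with $O(n^{k/2})$ gates for every fixed $k\ge5$. With QRAM, we go below the Grover exponent: there are absolute constants $\delta>0$ and $k_0$ such that a $k$-clique can be found in time $O(\binom nk^{1/2-\delta})$ whenever $k_0\le k\le n/2$. To our knowledge, this is the first polynomial improvement on the running time $n^{k/2}$ for any fixed $k\ge3$. All bounds are worst-case and unconditional. The constants $\delta$ and $k_0$ are far from practical.
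\end{abstract}

\begin{IEEEkeywords}
Clique finding, gate complexity, amplitude amplification, QRAM, tensor decomposition
\end{IEEEkeywords}

\section{Introduction}

A \emph{$k$-clique} is a set of $k$ pairwise adjacent vertices. The $k$-clique problem asks for such a set in a graph with $n$ vertices and $m$ edges. Classically, triangles can be found in time $n^{\omega+o(1)}$~\cite{IR} and $k$-cliques in time $n^{\omega k/3+O(1)}$~\cite{NP}. Here $\omega\ge2$ is the matrix multiplication exponent, for which the bound $9/4$ was recently announced~\cite{omega}. Grover's algorithm~\cite{Grover} with QRAM takes time $n^{k/2}$ up to logarithmic factors. Much smaller \emph{query} bounds are known~\cite{LeGall,CGP}, but they do not charge for the computation between queries.

Metwalli, Le Gall and Van Meter~\cite{MLV} replaced QRAM with explicit gates. Their circuit has size
\[
O\Bigl((m+kn)\tbinom nk^{1/2}\Bigr),
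\]
and they observed that for triangles the cost of reading the graph outweighs the quantum speedup. Later work improved the Toffoli count and depth of one iteration~\cite{Berry,Perriello}. Kazemikhah \emph{et al.}~\cite{KHA} need only $O(n)$ non-Clifford gates per iteration, though still $\Theta(n^2)$ gates in all on dense graphs.

In this paper we first reduce the cost of reading the graph.

\begin{theorem}\label{thm:small}
Fix $k\ge3$. There are uniform circuits of H, NOT, CNOT and Toffoli gates that find a $k$-clique, if there is one, with probability at least $2/3$. Their size is $O(n^2)$ for $k=3$, $O(n^2\log^{3/2}n)$ for $k=4$, and $O(n^{k/2})$ for $k\ge5$. Any such circuit that takes the adjacency matrix as input has size $\Omega(n^2)$.
\end{theorem}

For $k\ge5$ this is a constant number of gates per Grover iteration. Further progress therefore has to beat the iteration count itself. Our main result does so.

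\begin{theorem}\label{thm:large}
There are absolute constants $\delta>0$ and $k_0$ and a quantum algorithm with QRAM that, for $k_0\le k\le n/2$, finds a $k$-clique, if there is one, with probability at least $2/3$ in time
\[
O\Bigl(\tbinom nk^{1/2-\delta}\Bigr).
\]
In particular, the time is $O(n^{(1/2-\delta)k})$.
\end{theorem}

Table~\ref{tab} compares these bounds with earlier ones.

\begin{table}[t]
\centering
\caption{Asymptotic cost on dense graphs for fixed $k$}
\label{tab}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Without QRAM} & $k=3$ & $k=4$ & $k\ge5$\\ \hline
All gates~\cite{MLV,KHA} & $n^{7/2}$ & $n^4$ & $n^{k/2+2}$\\
Non-Clifford gates~\cite{KHA} & $n^{5/2}$ & $n^3$ & $n^{k/2+1}$\\
All gates, Theorem~\ref{thm:small} & $n^2$ & $n^2\log^{3/2}n$ & $n^{k/2}$\\ \hline
\textbf{With QRAM} & \multicolumn{3}{c|}{$k\ge k_0$}\\ \hline
Grover search~\cite{Grover} & \multicolumn{3}{c|}{$n^{k/2}\,\mathrm{polylog}\,n$}\\
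Theorem~\ref{thm:large} & \multicolumn{3}{c|}{$n^{(1/2-\delta)k}$}\\ \hline
\end{tabular}
\end{table}

Both constructions build on earlier ideas. Theorem~\ref{thm:small} combines the recursive blocking of cache-oblivious algorithms~\cite{FLPR,PS} with the recursive amplitude amplification of Aaronson and Ambainis~\cite{AA}. Similar recursions have been used to reduce the \emph{non-oracle} gates of Grover search~\cite{AdW,BM}.

Theorem~\ref{thm:large} starts from an identity of the kind discovered by Hrube\v{s}~\cite{Hrubes} for sums of squares. We prove it by the tensor-power dichotomy that Alman \emph{et al.}~\cite{ALPPW} use for hypercliques. They report that a related decomposition appears in the refutation of the Exponential Time Hypothesis~\cite{ETH}, and we claim no priority for the identities in Lemmas~\ref{lem:two} and~\ref{lem:three}. Our contribution is to turn them into a clique test that is faster than Grover search, given tables that each ignore one vertex, and to amortize the cost of those tables. Such tables resemble the simultaneous messages of Babai \emph{et al.}~\cite{BGKL}. Sharing a table across an inner search is an idea of Buhrman \emph{et al.}~\cite{BDH}.

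Section~\ref{bg} fixes the model and the basic tools. Section~\ref{imp} describes the circuits, and Section~\ref{ana} proves the two theorems. Section~\ref{dis} discusses qubit counts and limitations, and Section~\ref{con} concludes.

\section{Background}
\label{bg}

We write $[b]=\{0,\dots,b-1\}$ for an integer $b$, and $[P]\in\{0,1\}$ for the truth value of a statement $P$. Logarithms are binary, and $\Ot$ hides factors polylogarithmic in the number of vertices.

\subsection{The Circuit Model}

Circuits use H, NOT, CNOT and Toffoli gates on arbitrary qubits, and their \emph{size} is the number of gates. A NOT or Z gate with $w$ controls costs $O(w)$ gates and $O(w)$ scratch qubits, which it restores. In Theorem~\ref{thm:large} only, we also allow the QRAM gate
\[
|i\rangle|y\rangle|d\rangle\mapsto|i\rangle|y\oplus d_i\rangle|d\rangle .
\]
The register $d$ may hold data computed in superposition, as in Ambainis's algorithm for element distinctness~\cite{Amb}. Charging polylogarithmic time for this gate does not affect the theorem. All circuits below can be generated classically in time near-linear in their size.

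\begin{definition}
A \emph{finder} for a search problem is a unitary circuit with a read-only input in a basis state and with work qubits that start at zero. The work qubits include a flag and an output register. Whenever the flag is measured as 1, the output is a solution. The finder has \emph{success} $p$ if the flag is 1 with probability at least $p$ on every valid input that has a solution.
\end{definition}

We count only work qubits that are the target of some gate, so their number is at most the size.

\subsection{Amplitude Amplification}

Part (a) of the next lemma is standard. Part (b) loses almost nothing and does not require knowing the number of solutions, so it can be nested deeply.

\begin{lemma}\label{lem:amp}
Let $\A$ be a finder with size $T$, $W$ work qubits and success $p$.
\begin{enumerate}
\item[(a)] There is a finder with success $2/3$, size $O((T+\log(2/p))/\sqrt p)$ and $O(W+\log(2/p))$ work qubits.
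\item[(b)] If $L$ is odd and $3L^4p\le1/2$, there is a finder with success $L^2p(1-3L^4p)$, size $L(T+O(W+\log(1/p)))$ and $W+O(\log(1/p))$ work qubits.
\end{enumerate}
The implied constants are absolute.
\end{lemma}

\begin{proof}
Let $U=\A S_0\A^{-1}S_1$, where $S_0$ negates the all-zero state of the work qubits and $S_1$ negates the flagged states. Suppose $\A$ raises its flag with probability $\sin^2\theta$, where $0\le\theta\le\pi/2$. Then $U^i\A|0\rangle$ is a linear combination of the flagged and unflagged parts of $\A|0\rangle$, and it is flagged with probability $\sin^2((2i+1)\theta)$~\cite{BHMT}. Flagged outputs thus remain solutions.

We can switch $U$ off by switching off $S_0$ and $S_1$. A register prepared with H gates can therefore select $i$ at random without adding controls to $\A$. Assume from now on that $\sin^2\theta\ge p$.

(a) Let $I$ be the power of two in $[1/\sqrt p,2/\sqrt p)$, and choose $i\in[I]$ uniformly. If $I\ge1/\sin2\theta$, the flag probability is at least $1/4$~\cite[Lemma~2]{BBHT}. This condition holds when $\theta\le\pi/4$. Otherwise $\A$ alone succeeds with probability at least $1/2$. Run $\A$ once and the randomized procedure four times, and copy the first flagged output. Since $1-(3/4)^4>2/3$, this suffices.

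(b) Let $\eta$ be the power of $1/2$ in $[L^4p,2L^4p)$. Take $i=0$ with probability $\eta$, and $i=(L-1)/2$ otherwise. The circuit contains $L$ copies of $\A$ or $\A^{-1}$. If $L\theta>\pi/2$, then $\sin\theta\ge1/L$, and the branch $i=0$ contributes at least $\eta/L^2\ge L^2p$. If $L\theta\le\pi/2$, the other branch contributes at least
\begin{align*}
(1-\eta)\sin^2(L\sqrt p)&\ge(1-2L^4p)\,L^2p\,(1-L^2p/3)\\
&\ge L^2p(1-3L^4p).\qedhere
\end{align*}
\end{proof}

\subsection{Regrouping Two Equality Tests}

All algebra on functions below is over $\F$. For $d$-bit strings, the function $[x=x'][y=y']$ has rank $2^{2d}$ as a matrix with rows $(x,y)$. It also has rank $2^{2d}$ with rows $(x,y')$. Nevertheless, it is the sum of two functions that each have smaller rank in one of these arrangements.

\begin{lemma}\label{lem:two}
Let $d\ge1$. There are functions $P_\rho,Q_\rho,P'_\rho,Q'_\rho$, indexed by strings $\rho$ of $\lceil9d/5\rceil$ bits, such that for all $x,x',y,y'\in\{0,1\}^d$,
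\begin{multline}\label{eq:two}
[x=x'][y=y']=\sum_\rho P_\rho(x,y)Q_\rho(x',y')\\
+\sum_\rho P'_\rho(x,y')Q'_\rho(x',y).
\end{multline}
Their truth tables can be computed in time $2^{O(d)}$.
\end{lemma}

\begin{proof}
Expanding both sides shows that
\[
(1+x_i+x'_i)(1+y_i+y'_i)=\alpha_i+\alpha'_i,
\]
where
\begin{align*}
\alpha_i&=(x_i+y_i)(x'_i+y'_i),\\
\alpha'_i&=(1+x_i+y'_i)(1+x'_i+y_i).
\end{align*}
The left side of \eqref{eq:two} is therefore $\prod_i(\alpha_i+\alpha'_i)$. Expand this into $2^d$ products. Let $Z$ be the sum of those with at least $d/2$ factors $\alpha_i$, and let $Z'$ be the sum of the others.

Choose a basis of the four-dimensional space of functions of $(x_i,y_i)$ that contains $x_i+y_i$. For fixed $(x',y')$, the function $Z$ is a combination of products of basis functions in which at least $d/2$ factors are the functions $x_i+y_i$. The number of these products is
\[
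\sum_{j\ge d/2}\binom dj3^{d-j}\le12^{d/2}\le2^{9d/5},
\]
because $12^5\le2^{18}$. This bounds the rank of $Z$ with rows $(x,y)$. The same argument with $1+x_i+y'_i$ bounds the rank of $Z'$ with rows $(x,y')$. Gaussian elimination finds both factorizations.
\end{proof}

\section{Implementation}
\label{imp}

We describe two constructions. The block-based search gives Theorem~\ref{thm:small}. The table-based oracle, used inside a nested search, gives Theorem~\ref{thm:large}. Both take a multipartite graph and look for a clique with one vertex in each part.

\subsection{Block-based Search}
\label{block}

Fix $k$ and a constant $r\ge2$ that is a power of two. We define a finder $\mathcal B_j$ for $k$ parts of $r^j$ vertices each. Its input consists of the $\binom k2$ adjacency matrices between parts. The finder $\mathcal B_0$ writes the AND of its input bits to its flag. For $j\ge1$, consider the following circuit $\A_j$.
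\begin{enumerate}
\item Divide each part into $r$ equal blocks. With $k\log r$ H gates, choose one block from each part.
\item Copy the submatrices between the chosen blocks into a fresh register. For each pair of parts, this takes $r^2$ copy operations, each controlled on one value of the two block numbers.
\item Run $\mathcal B_{j-1}$ on that register. Keep its flag, and prefix its output with the block numbers.
\end{enumerate}
We obtain $\mathcal B_j$ by applying Lemma~\ref{lem:amp} to $\A_j$, with parameters chosen in Section~\ref{gates}. Steps 1 and 2 cost $O(r^{2j})$ gates. If $\mathcal B_{j-1}$ has success $p$, then $\A_j$ has success $p/r^k$. In this way the frequently executed levels touch only small registers.

\subsection{Splitting a Product of Vectors}
\label{split}

The second construction needs a many-variable version of Lemma~\ref{lem:two}. Let $b=2^\beta\ge2$. Consider $t$ \emph{columns}, where column $j$ has three variables $z_j^0,z_j^1,z_j^2\in[b]$, and put
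\[
\EQ_t=\prod_{j=1}^t[z_j^0=z_j^1=z_j^2].
\]

\begin{definition}
Choose a permutation $\pi_j$ of $\{0,1,2\}$ for each column. For $i\in\{0,1,2\}$, \emph{hub} $i$ is the tuple $Z_i=(z_j^{\pi_j(i)})_j$, which has one variable from each column. A \emph{term of width} $\ell$ is a function
\[
\sum_{e_0,e_1,e_2}F_0(Z_0,e_1,e_2)\,F_1(Z_1,e_0,e_2)\,F_2(Z_2,e_0,e_1),
\]
where the $F_i$ are arbitrary, and the \emph{links} $e_0,e_1,e_2$ range over bit strings of fixed lengths that sum to $\ell$.
\end{definition}

The definition is symmetric in the three hubs. We can also increase the width at will by adding link bits that are forced to be zero.

\begin{lemma}\label{lem:three}
Let $t=2^{128}$ and $N=b^t$. Then $\EQ_t$ is a sum of $2^{t-1}$ terms of a width $\ell$ with $2^\ell\le N^{1/15}$. The terms can be computed in time $b^{O(1)}$.
\end{lemma}

\begin{proof}
We write $\EQ_{2^h}$ as a sum of $2^{2^h-1}$ terms of width $\ell_h$, by induction on $h$. For one column,
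\[
[z^0=z^1=z^2]=\sum_{e_1,e_2}[z^0=e_1=e_2][z^1=e_2][z^2=e_1],
\]
so $\ell_0=2\beta$.

Now $\EQ_{2^{h+1}}$ is the product of two copies of $\EQ_{2^h}$ on disjoint columns. Take one term from each, with factors $F_i,F'_i$ and links $e_i,e'_i$. It suffices to write their product as a sum of two terms.

Let $d=\lceil\ell_h/3\rceil$. After renaming hubs, both $e_2$ and $e'_2$ have at least $d$ bits. Write $e_2=(x,\bar e)$ and $e'_2=(y,\bar e')$ with $x,y\in\{0,1\}^d$. Showing only these $d$-bit arguments, the product of the two terms is
\[
\sum[x=x'][y=y']\,F_0(x)F_1(x')F_2\,F'_0(y)F'_1(y')F'_2,
\]
summed over $x',y'$ and all links. Substitute \eqref{eq:two}. Its first sum gives a term whose three factors are
\begin{gather*}
\sum_{x,y}P_\rho(x,y)F_0(x)F'_0(y),\\
\sum_{x',y'}Q_\rho(x',y')F_1(x')F'_1(y'),\qquad F_2F'_2 .
\end{gather*}
Its links are $(e_0,e'_0)$, $(e_1,e'_1)$ and $(\rho,\bar e,\bar e')$. The second sum gives a term whose factors are
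\begin{gather*}
\sum_{x,y'}P'_\rho(x,y')F_0(x)F'_1(y'),\\
\sum_{x',y}Q'_\rho(x',y)F_1(x')F'_0(y),\qquad F_2F'_2 .
\end{gather*}
Its links are $(e_0,e'_1)$, $(e_1,e'_0)$ and $(\rho,\bar e,\bar e')$. In both terms, each new hub joins one hub from each half, so it has one variable from every column. Both have width
\[
\ell_{h+1}=2\ell_h-2d+\lceil9d/5\rceil\le\tfrac{29}{15}\ell_h+1.
\]
It follows that $\ell_{h+1}+2\le\frac{29}{15}(\ell_h+2)$. As $\ell_0+2\le4\beta$,
\[
\ell_{128}\le4\beta t\,(29/30)^{128}\le4\beta t\exp(-64/15)<\beta t/15.
\]
The construction has a constant number of steps, each on truth tables of size $b^{O(1)}$.
\end{proof}

From now on $t=2^{128}$ and $N=b^t$. The important feature of the next lemma is that its exponent $2/5$ is below $1/2$.

\begin{lemma}\label{lem:vec}
Let $v$ denote a family of vectors $v_j^c:[b]\to\F$, for $1\le j\le t$ and $c\in\{0,1,2\}$. For all $v$ and all $z\in[b]^t$, there is an identity
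\begin{equation}\label{eq:vec}
\prod_{j,c}v_j^c(z_j)=\sum_\tau\sum_\rho g_{\tau,\rho}(v)\,f_{\tau,\rho}(v,z),
\end{equation}
where the functions $g$ and $f$ have the following properties.
\begin{enumerate}
\item[(i)] The index $\tau$ takes $O(1)$ values. For each of them, $\rho$ takes at most $N^{2/5}$ values.
\item[(ii)] For each $\tau$ there is a word $u=u(\tau)\in\{0,1,2\}^t$ such that the functions $f_{\tau,\rho}$ depend on none of $v_1^{u_1},\dots,v_t^{u_t}$.
\item[(iii)] All values of $g$ together can be computed from $v$ with $O(N^{16/15})$ gates, and all values of $f$ with $b^{O(1)}$ gates.
\end{enumerate}
\end{lemma}

\begin{proof}
With $z^0=z$, the left side of \eqref{eq:vec} equals
\[
\sum_{z^1,z^2\in[b]^t}\EQ_t\cdot\prod_{j,c}v_j^c(z_j^c).
\]
Substitute Lemma~\ref{lem:three}, and let $\tau$ index its terms. Fix a term, write $e=(e_0,e_1,e_2)$, and put $J_i=\{j:\pi_j(i)=0\}$. These three sets partition the columns, so after renaming hubs we have $|J_0|\le t/3$.

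Each summed variable $z_j^1$ or $z_j^2$ lies in exactly one hub. The term therefore contributes
\[
\sum_eG_0(e,z_{J_0})\,G_1(e,z_{J_1})\,G_2(e,z_{J_2}),
\]
where, for $y\in[b]^{J_i}$,
\begin{equation}\label{eq:G}
G_i(e,y)=\sum_{\substack{\zeta\in[b]^t\\ \zeta_{J_i}=y}}F_i(\zeta,e)\prod_jv_j^{\pi_j(i)}(\zeta_j).
\end{equation}
Here $F_i$ ignores $e_i$. Let $\rho=(e,y)$ with $y\in[b]^{J_0}$, and define
\begin{align*}
g_{\tau,\rho}&=G_0(e,y),\\
f_{\tau,\rho}&=[z_{J_0}=y]\,G_1(e,z_{J_1})\,G_2(e,z_{J_2}).
\end{align*}
This gives \eqref{eq:vec}. The number of indices $\rho$ is at most $N^{1/15}N^{1/3}=N^{2/5}$, which proves (i).

For (ii), take $u_j=\pi_j(0)$. The vector $v_j^{u_j}$ occurs in neither $G_1$ nor $G_2$.

For (iii), note that the sums \eqref{eq:G}, over all $e$ and $y$, contain $2^\ell N\le N^{16/15}$ monomials. These have constant degree and fixed coefficients, which we build into the circuit.
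\end{proof}

\subsection{Table-based Oracle}
\label{oracle}

Put $s=3^{3t}$ and $K=s+3t$. Consider a $K$-partite graph with $M$ vertices in each part, where $M$ is a power of two. Suppose adjacency can be tested with $D\ge1$ gates. We call $3t$ of the parts \emph{columns} and the other $s$ parts \emph{rows}. The rows are named by the words $u\in\{0,1,2\}^{3t}$.

Fix a block of $b$ vertices in each column, and identify each block with $[b]$. Let $x=(x_u)_u$ consist of one vertex from each row. We want to know whether one of the $N^3$ tuples $z\in[b]^{3t}$ completes $x$ to a clique. Grover search would take about $N^{3/2}$ steps. The oracle will take about $N^{6/5}$.

Choose a uniformly random function $\xi:[b]^{3t}\to\F$, and let
\[
\sigma(z)=\xi(z)\,[z\text{ is a clique}].
\]
For a vertex $y$ in the block of column $j$, let
\begin{equation}\label{eq:v}
v_j^c(y)=\prod_{u:\,u_j=c}[x_u\text{ is adjacent to }y].
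\end{equation}
Finally, define
\[
\val(x)=\sum_{z\in[b]^{3t}}\sigma(z)\prod_{j=1}^{3t}\prod_{c=0}^2v_j^c(z_j).
\]
Call $x$ \emph{marked} if it is a clique and $\val(x)=1$. For a clique $x$, the value $\val(x)$ is the sum of $\xi(z)$ over all completions $z$ of $x$. Hence a marked tuple has a completion, and a tuple with a completion is marked with probability $1/2$.

Divide the columns into three groups of $t$. Apply Lemma~\ref{lem:vec} to each group and multiply the three identities. The result again has the form \eqref{eq:vec}, where $\tau$ and $\rho$ are now triples and take $O(N^{6/5})$ values together. Let $u(\tau)\in\{0,1,2\}^{3t}$ be the concatenation of the three words. It is the name of a row. We obtain
\begin{equation}\label{eq:val}
\val(x)=\sum_{\tau,\rho}g_{\tau,\rho}(v)\,\phi_{\tau,\rho},
\end{equation}
where $\phi_{\tau,\rho}=\sum_z\sigma(z)f_{\tau,\rho}(v,z)$.

By \eqref{eq:v}, the vertex $x_u$ affects only the vectors $v_j^{u_j}$. By Lemma~\ref{lem:vec}(ii), \emph{the bit $\phi_{\tau,\rho}$ does not depend on $x_{u(\tau)}$}.

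Define the \emph{record} $\Phi_u$ as the list of all $\phi_{\tau,\rho}$ with $u(\tau)=u$. It has $O(N^{6/5})$ bits. It can be computed before $x_u$ is chosen, by putting any vertex of row $u$ in its place. Given $x$ and the $s$ records, the oracle computes $v$, then $g$, then \eqref{eq:val}. It also checks that $x$ is a clique.

\subsection{Nested Search}
\label{nested}

Records are expensive, so each must serve many oracle calls. Renumber the rows $1,\dots,s$. Let $C=b^\kappa$ for an integer constant $\kappa$ chosen below, and set
\begin{equation}\label{eq:sizes}
r_i=C^{2^i},\qquad V_i=r_1\cdots r_i=C^{2^{i+1}-2},
\end{equation}
with $V_0=1$. We will ensure that $r_s\le M$. Divide row $i$ into blocks of $r_i$ vertices, and each column into blocks of $b$ vertices.

Fix $\xi$, one block in each column, and one block $I_i$ in each row $i$. We define finders $\mathcal S_0,\dots,\mathcal S_s$ that can read these choices. The finder $\mathcal S_i$ also receives
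\begin{itemize}
\item the vertices $x_{i+1},\dots,x_s$, and
\item for each $u>i$, a table of the records $\Phi_u$ for all $(x_1,\dots,x_{u-1})\in I_1\times\dots\times I_{u-1}$, at the given values of $x_{u+1},\dots,x_s$.
\end{itemize}
It searches $I_1\times\dots\times I_i$ for vertices that make $x$ marked.

The finder $\mathcal S_0$ fetches one record from each table with QRAM gates and runs the oracle. For $i\ge1$, the finder $\mathcal S_i$ has two steps.
\begin{enumerate}
\item Compute the table for row $i$, which has $V_{i-1}$ records. This does not require $x_i$.
\item Apply Lemma~\ref{lem:amp}(a) to the circuit that chooses $x_i\in I_i$ uniformly and runs $\mathcal S_{i-1}$.
\end{enumerate}
The table is a read-only input to step 2, so it is not recomputed during that amplification. By induction, each $\mathcal S_i$ has success $2/3$.

The outermost finder chooses $\xi$ and all $K$ blocks uniformly and runs $\mathcal S_s$, which needs no tables. It then tries all $N^3$ completions of the returned tuple, and raises its flag if one is a clique. We amplify this finder by Lemma~\ref{lem:amp}(a).

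\section{Analysis}
\label{ana}

We first count the gates of the block-based search. We then bound the running time of the nested search and extend it to all large $k$.

\subsection{Gate Count Analysis}
\label{gates}

We prove Theorem~\ref{thm:small}. Take $k$ copies of the vertex set as the parts, and pad them with isolated vertices to size $r^h\in[n,rn)$. Use the adjacency matrix between every two parts. Its diagonal is zero, so a solution consists of $k$ distinct vertices. Let $T_j$ be the size of $\mathcal B_j$.

\subsubsection{Triangles}
Use Lemma~\ref{lem:amp}(a) at every level. Then $\A_j$ has success $2/(3r^3)$, and
\[
T_j\le c\,r^{3/2}\,T_{j-1}+O(r^{2j}),
\]
where $c$ is independent of $r$. Fix $r$ so large that $c\,r^{3/2}\le r^2/2$. Then $T_j/r^{2j}\le\frac12T_{j-1}/r^{2(j-1)}+O(1)$, and so $T_h=O(n^2)$.

\subsubsection{Larger Cliques}
For $k\ge4$ we cannot afford to lose a constant factor at every level. Take $r=4$, and at level $j$ use Lemma~\ref{lem:amp}(b) with an odd number $L_j$. Write
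\[
\Lambda_j=L_1\cdots L_j,\qquad\gamma_j=\Lambda_j/2^{kj},\qquad\gamma_0=1.
\]
For $k\ge5$, take $L_j=2^k-1$. For $k=4$, take $L_j=15$ if $\gamma_{j-1}\ge1$ and $L_j=17$ otherwise. This keeps $\gamma_j$ in $[15/16,17/16]$.

Since $\mathcal B_0$ is exact, it has in particular success
\[
p_0=\Bigl(8\cdot4^k\sum_{j=0}^{h-1}\gamma_j^2\Bigr)^{-1}.
\]
This is $\Theta(1)$ for $k\ge5$ and $\Theta(1/h)$ for $k=4$. Put $\lambda_j=3L_j^4p_{j-1}/4^k$. Provided $\lambda_j\le1/2$, Lemma~\ref{lem:amp}(b) gives $\mathcal B_j$ success
\[
p_j=p_{j-1}(L_j/2^k)^2(1-\lambda_j).
\]
By induction, $p_{j-1}\le p_0\gamma_{j-1}^2$. Since $3(17/16)^4<4$, we get $\lambda_j\le4^{k+1}p_0\gamma_{j-1}^2$. These bounds sum to $1/2$. Hence the lemma applies at every level, and
\[
p_j\ge p_0\gamma_j^2/2 .
\]

Let $\mu=\log(1/p_0)$. Then $\log(1/p_j)=O(j+\mu)$, so $\mathcal B_j$ has $O(16^j+j\mu)$ work qubits. Therefore
\[
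T_j\le L_j\bigl(T_{j-1}+O(16^j+j\mu)\bigr).
\]
Unrolling the recurrence gives $T_h=O(\Lambda_h\Sigma)$, where
\[
\Sigma=\sum_{j=1}^h\frac{16^j+j\mu}{\Lambda_{j-1}} .
\]
For $k\ge5$ we have $\Lambda_j\ge31^j$ and $\mu=O(1)$, so $\Sigma=O(1)$. For $k=4$ we have $\Lambda_j=\Theta(16^j)$ and $\mu=O(\log 2h)$, so $\Sigma=O(h)$.

One final use of Lemma~\ref{lem:amp}(a) gives success $2/3$ with size
\[
O\Bigl(\frac{\Lambda_h\Sigma}{\gamma_h\sqrt{p_0}}\Bigr)=O\Bigl(\frac{n^{k/2}\,\Sigma}{\sqrt{p_0}}\Bigr).
\]
This is $O(n^{k/2})$ for $k\ge5$ and $O(n^2\log^{3/2}n)$ for $k=4$.

\subsubsection{Lower Bound}
Fix a pair of vertices, and take the graph whose edges form a single $k$-clique containing that pair. Deleting the edge between the pair changes the answer. Thus each of the $\binom n2$ input bits must be read by some gate. A gate acts on at most three qubits, so the size is $\Omega(n^2)$. This completes the proof of Theorem~\ref{thm:small}.\hfill$\square$

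\subsection{Time Complexity Analysis}

We now prove Theorem~\ref{thm:large}, in the notation of Sections~\ref{oracle} and~\ref{nested}. The numbers $t$, $s$ and $K$ are absolute constants.

\subsubsection{Oracle and Record Complexities}
The vectors $v$ require $O(b)$ adjacency tests. By Lemma~\ref{lem:vec}(iii), the values of $g$ for each of the three groups cost $O(N^{16/15})$ gates. Forming their products, fetching the records and evaluating \eqref{eq:val} costs $\Ot(N^{6/5})$ more. Writing $R_i$ for the size of $\mathcal S_i$, we have
\[
R_0=\Ot(DN^{6/5}).
\]

A record can be computed from its definition with $b^{O(1)}$ gates and adjacency tests. Fix $\kappa$ so large that $C=b^\kappa$ is at least $N^3$, that one record costs $\Ot(DC)$ gates, and that the classical construction in Lemma~\ref{lem:three} takes time $O(C)$.

\subsubsection{Nested Search Complexity}
The two steps of $\mathcal S_i$ give
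\[
R_i=\Ot(DCV_{i-1})+\Ot(\sqrt{r_i}\,R_{i-1}).
\]
By \eqref{eq:sizes}, $CV_{i-1}=\sqrt{V_i}$. There are only constantly many levels, so induction yields
\[
R_s=\Ot\bigl(DN^{6/5}\sqrt{V_s}\bigr).
\]
Choosing $\xi$ and trying the completions costs $\Ot(DC)$, which is within this bound.

Suppose the graph has a $K$-clique, and fix one. The chosen blocks contain it with probability $N^3V_s/M^K$. Its row vertices are then marked with probability $1/2$, and in that case $\mathcal S_s$ succeeds with probability at least $2/3$. The outermost finder thus has success $N^3V_s/(3M^K)$. After amplification, its size is
\[
\Ot\Bigl(DN^{6/5}\sqrt{V_s}\cdot\frac{M^{K/2}}{N^{3/2}\sqrt{V_s}}\Bigr)
=\Ot\Bigl(\frac{DM^{K/2}}{N^{3/10}}\Bigr).
\]

Take $b$ to be the largest power of two with $r_s=b^{\kappa2^s}\le M$. If $b<2$, then $M$ is bounded and we search exhaustively. Otherwise $N\ge b\ge\frac12M^{1/(\kappa2^s)}$. With $\varepsilon=1/(4\kappa2^s)$, the logarithmic factors are absorbed, and the $K$-partite problem is solved in time
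\begin{equation}\label{eq:K}
O\bigl(DM^{K/2-\varepsilon}\bigr).
\end{equation}

\subsubsection{Total Complexity}
We reduce general $k$ to \eqref{eq:K} by grouping vertices, as in~\cite{NP}. Let $k'=\lceil k/K\rceil$. Add $Kk'-k$ vertices adjacent to all others. Then add fewer than $K$ isolated vertices, so that the total is a multiple $Kn'$ of $K$. The new graph has a $Kk'$-clique exactly when the old one has a $k$-clique, and any such clique contains an old $k$-clique.

Split the vertices at random into $K$ classes of size $n'$. A fixed $Kk'$-clique has $k'$ vertices in each class with probability
\[
\binom{n'}{k'}^K\Big/\binom{Kn'}{Kk'}\ge(Kk'+1)^{-K}.
\]
Indeed, there are at most $(Kk'+1)^K$ vectors of intersection sizes. By log-concavity of binomial coefficients, the balanced vector is the most likely. So $n^{O(1)}$ independent trials suffice.

For each trial, form a $K$-partite graph whose vertices are the $k'$-subsets of the classes. Two subsets from different classes are adjacent if their union is a clique. This graph need not be stored, since decoding two indices and testing the union costs $D=n^{O(1)}$ gates. Pad its parts to a power of two $M<2\binom{n'}{k'}$. Then
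\[
M^K\le2^K\binom{Kn'}{Kk'}\le n^{O(1)}\binom nk,
\]
because $Kn'-n$ and $Kk'-k$ lie between $0$ and $2K$.

By \eqref{eq:K}, all trials together take time
\[
O\Bigl(n^{a}\tbinom nk^{1/2-\varepsilon/K}\Bigr)
\]
for an absolute constant $a\ge1$. Set $\delta=\varepsilon/(2K)$ and $k_0=\lceil a/\delta\rceil$. For $k_0\le k\le n/2$ we have $\binom nk\ge\binom n{k_0}\ge(n/k_0)^{k_0}$, and hence $n^a=O(\binom nk^\delta)$. This completes the proof of Theorem~\ref{thm:large}.\hfill$\square$

\section{Discussion}
\label{dis}

\subsection{Number of Qubits}

The circuits of Theorem~\ref{thm:small} use $O(n^2)$ qubits, whereas those of~\cite{MLV} compile the graph into the gates and use $O(n)$. Our input bits act only as controls, so they can be compiled away as well.

To reduce the work space, pad $n$ to a power of four and choose a block of $\sqrt n$ vertices in each part. Load the $O(n)$ adjacency bits between these blocks with $O(n^2)$ gates, and run the block-based search on them. Amplifying by Lemma~\ref{lem:amp}(a) gives
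\[
O\bigl(n^{k/4+2}+n^{k/2}\bigr)
\]
gates on $O(n)$ qubits. On dense graphs this improves on~\cite{MLV} for every fixed $k\ge3$, with the same order of width. For $k\ge8$ it keeps the full bound of Theorem~\ref{thm:small}.

\subsection{Limitations}

The results are asymptotic, and we report no simulations or device runs. We assume ideal gates and all-to-all connectivity.

Theorem~\ref{thm:large} shows that $k/2$ is not the optimal exponent, but it does not give a usable algorithm. Our unoptimized proof has $K>3^{3\cdot2^{128}}$ and $\delta<2^{-s}$. It needs QRAM over quantum data, and it says nothing about triangles. Its interest lies in fixed or slowly growing $k$. When $k$ is close to linear in $n$, algorithms for maximum clique can be faster, and we claim no record there.

\section{Conclusion}
\label{con}

We improved gate-based clique finding in two ways. Loading the graph in nested blocks gives linear-size circuits for triangles and nearly linear-size circuits for 4-cliques. For every fixed $k\ge5$ it gives the full Grover speedup without QRAM. With QRAM, tables that each ignore one vertex lower the exponent below $k/2$ for all large $k$.

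Three questions remain open. Do 4-cliques have circuits of size $O(n^2)$? What is the smallest $k$ for which the exponent $k/2$ can be beaten? Can it be beaten without QRAM?

\end{document}
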